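\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\title{The sharp hot spots ratio of high-dimensional convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Dios Pont, Hsu and Taylor found the largest hot spots ratio of a Lipschitz domain in $\RR^d$, showed that it tends to $\sqrt e$ as $d\to\infty$, and conjectured that convex domains reach the same limit. We prove this conjecture. We also prove that a first Neumann eigenfunction $\psi$ of a convex domain, in any dimension, satisfies $\|\psi\|_{L^\infty(\Omega)}<\sqrt e\,\|\psi\|_{L^\infty(\partial\Omega)}$. By our examples, $\sqrt e$ is the optimal dimension-free constant in this inequality. Finally, we show that the convex hot spots ratio approaches its limit from below, and we find the exact exponential rate for the volume of the set on which $\psi$ exceeds a given multiple of its boundary maximum.
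\end{abstract}

\section{Introduction}

Let $\Omega\subset\RR^d$ be a bounded Lipschitz domain, let $\mu_\Omega$ be its first positive Neumann eigenvalue, and let $\psi_\Omega$ be any corresponding eigenfunction. This function describes the shape of a generic temperature distribution in an insulated body shortly before equilibrium. The \emph{hot spots} conjecture of Rauch \cite{Rauch} predicted that its extrema lie on $\partial\Omega$.

In the plane, the prediction fails for domains with holes \cite{BW}. It holds for lip domains \cite{AB04} and for triangles \cite{JM}, and a recent preprint \cite{OAI} proves it for all smooth simply connected domains. In $\RR^3$ there are starlike counterexamples \cite{AB26}. Convexity does not save the conjecture either: de Dios Pont \cite{dD} constructed convex counterexamples in all large dimensions. His construction is perturbative, and the interior maximum exceeds the boundary maximum by an unspecified small factor.

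Steinerberger \cite{St} showed that this factor is bounded by a universal constant for all smooth domains, and Mariano, Panzo and Wang \cite{MPW} improved his bounds. We will use the following quantities.

\begin{definition}
For $d\ge2$, let
\[
S_d:=\sup_{\Omega\text{ Lipschitz}}\frac{\max_{\overline\Omega}\psi_\Omega}{\max_{\partial\Omega}\psi_\Omega},\qquad
C_d:=\sup_{\Omega\text{ convex}}\frac{\max_{\overline\Omega}\psi_\Omega}{\max_{\partial\Omega}\psi_\Omega},\qquad
C_d^*:=\sup_{\Omega\text{ convex}}\frac{\|\psi_\Omega\|_{L^\infty(\Omega)}}{\|\psi_\Omega\|_{L^\infty(\partial\Omega)}},
\]
where the suprema run over bounded domains in $\RR^d$ and over all their first eigenfunctions. For $\alpha>1$, let $\V_d(\alpha)$ and $\V_d^{\rm conv}(\alpha)$ be the suprema of $|\{\psi_\Omega\ge\alpha\max_{\partial\Omega}\psi_\Omega\}|/|\Omega|$ over the Lipschitz and the convex domains, respectively.
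\end{definition}

Choosing the sign of $\psi_\Omega$ shows that $C_d^*\le C_d\le S_d$. The ratio of $L^\infty$ norms is the one originally considered in \cite{St}.

Write $p_d^2$ for the first positive Neumann eigenvalue of the unit ball of $\RR^d$, and set
\[
\J_d(\rho):=\Gamma(d/2)\,(2/\rho)^{d/2-1}J_{d/2-1}(\rho),\qquad \eta_d(r):=\frac{\J_d(p_dr)}{\J_d(p_d)}.
\]
The function $\J_d$ is positive and decreasing on $[0,p_d]$, with $\J_d(0)=1$. De Dios Pont, Hsu and Taylor \cite{DHT} proved that
\begin{equation}\label{eq:DHT}
S_d=\eta_d(0),\qquad \V_d(\eta_d(r))=r^d\quad(0<r<1),\qquad \eta_d(r)\to e^{(1-r^2)/2}\ \text{ uniformly on }[0,1].
\end{equation}
For instance, $S_3=2.3861\dots$, $S_{100}=1.6613\dots$, and $S_d\to\sqrt e=1.6487\dots$. Their extremizing domains are balls perforated by a fine sieve, and are very far from convex. They nevertheless conjectured \cite[Section 1]{DHT} that $C_d\to\sqrt e$. Our first result confirms this. We call a set or a function \emph{unconditional} if it is invariant under changing the sign of any coordinate.

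\begin{theorem}\label{thm:main}
We have
\[
\lim_{d\to\infty}C_d=\lim_{d\to\infty}C_d^*=\sqrt e.
\]
The limit is realized by smooth unconditional convex domains $\Omega_d\subset\RR^d$ for which $\mu_{\Omega_d}$ is simple.
\end{theorem}

The eigenfunctions in the extremizing sequences of \cite{DHT} take very large negative values on the boundary. Theorem~\ref{thm:main} shows that the limit $\sqrt e$ can also be reached with $|\psi_\Omega|$ controlled on all of $\partial\Omega$.

Our second result holds in every dimension and identifies $\sqrt e$ as an optimal constant.

\begin{theorem}\label{thm:sharp}
For every $d\ge2$,
\[
C_d^*\le \frac{\eta_d(0)}{\eta_d\big((5/13)^{1/d}\big)}<\sqrt e .
\]
Consequently, every bounded convex domain in every dimension satisfies
\[
\|\psi_\Omega\|_{L^\infty(\Omega)}<\sqrt e\,\|\psi_\Omega\|_{L^\infty(\partial\Omega)},
\]
and $\sqrt e$ cannot be replaced by a smaller constant.
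\end{theorem}

For $d=2$ more is known: Deng, Jiang and Yang proved $C_2^*<1.48$ in \cite{DJY1} and then $C_2^*=1$ in \cite{DJY2}. For $d\ge3$ we know of no earlier bound better than $S_d$.

Theorem~\ref{thm:sharp} controls the extremum of $\psi_\Omega$ of larger modulus. In high dimensions we can control both extrema.

\begin{theorem}\label{thm:below}
There are absolute constants $c>0$ and $d_0$ such that $C_d\le\sqrt e-c\,\dfrac{\log d}{d}$ for all $d\ge d_0$.
\end{theorem}

The examples behind Theorem~\ref{thm:main} reproduce the whole limiting profile $e^{(1-r^2)/2}$. As a result, convex domains also saturate the volume bound in \eqref{eq:DHT} on the exponential scale.

\begin{corollary}\label{cor:volume}
For $1<\alpha<\sqrt e$,
\[
\lim_{d\to\infty}\V^{\rm conv}_d(\alpha)^{2/d}=\lim_{d\to\infty}\V_d(\alpha)^{2/d}=1-2\log\alpha .
\]
\end{corollary}

\begin{remark}
We have not proved that $C_d<\sqrt e$ in the finitely many dimensions not covered by Theorem~\ref{thm:below}. Our lower bound uses compactness, so it gives neither a rate of convergence nor an explicit dimension in which $C_d>1$.
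\end{remark}

\paragraph{Organization of the paper:} Section~\ref{sec:upper} contains the gradient estimates used throughout, and the upper bound in Theorem~\ref{thm:sharp}. Section~\ref{sec:lower} describes the construction and reduces Theorem~\ref{thm:main} to two propositions. The first concerns an effective parabolic problem and is proved in Section~\ref{sec:effective}. The second transfers that problem to convex domains and is proved in Section~\ref{sec:barrel}. Theorem~\ref{thm:below} and Corollary~\ref{cor:volume} are proved in Section~\ref{sec:asymptotics}.

\section{The upper bound}\label{sec:upper}

The rearrangement bound of \cite{DHT} improves when $\psi_\Omega$ exceeds its boundary maximum on only a small portion of $\Omega$. On a convex domain, a gradient estimate limits the size of this portion.

\subsection{Gradient estimates}

The lower bound will require these estimates in the presence of a weight. A \emph{convex body} is a compact convex set with nonempty interior.

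\begin{definition}[cf.\ \cite{dD}]
A \emph{convex pair} $(K,V)$ consists of a convex body $K$ and a convex Lipschitz function $V$ on $K$. Let $\nu$ be the probability measure on $K$ proportional to $e^{-V}dz$. An eigenfunction with eigenvalue $\lambda$ is a nonzero $\phi\in H^1(K)$ such that
\begin{equation}\label{eq:weak}
\int\nabla\phi\cdot\nabla\zeta\,d\nu=\lambda\int\phi\,\zeta\,d\nu\qquad\text{for all }\zeta\in H^1(K).
\end{equation}
We write $\lambda_{K,V}$ for the first positive eigenvalue and $P^V_t$ for the associated semigroup. When $V=0$ we write $P_t$; this is the Neumann heat semigroup of $K$.
\end{definition}

We use two standard facts. First, $P_t^V$ is bounded from $L^2$ to $L^\infty$ for $t>0$, by the Sobolev inequality on $K$. Second,
\begin{equation}\label{eq:commute}
|\nabla P^V_tf|\le P^V_t|\nabla f|\quad\text{a.e., for all }f\in H^1(K).
\end{equation}
Indeed, a log-concave measure on a convex body defines an $\mathrm{RCD}(0,\infty)$ space \cite{AGS}, and \eqref{eq:commute} holds on all such spaces \cite{Sav}.

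\begin{lemma}\label{lem:kato}
Let $\phi$ be an eigenfunction of a convex pair with eigenvalue $\lambda$, and let $g=|\nabla\phi|$. Then $\phi$ is Lipschitz, $g\in H^1\cap L^\infty$, and
\begin{equation}\label{eq:kato}
\int\nabla g\cdot\nabla\zeta\,d\nu\le\lambda\int g\,\zeta\,d\nu\qquad\text{for all }0\le\zeta\in H^1(K).
\end{equation}
Moreover, for $\chi\in C^{1,1}$ and $\xi\in H^1\cap L^\infty$,
\begin{equation}\label{eq:chain}
\int\nabla\chi(\phi)\cdot\nabla\xi\,d\nu=\int\big(\lambda\phi\chi'(\phi)-\chi''(\phi)g^2\big)\xi\,d\nu.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:commute}, $e^{-\lambda t}g\le P_t^Vg$. Hence $g$ is bounded and $\phi$ is Lipschitz. It also follows that $t^{-1}\langle g-P^V_tg,\zeta\rangle\le\lambda\langle g,\zeta\rangle$ for $\zeta\ge0$. Taking $\zeta=g$, the spectral theorem gives $g\in H^1$. Letting $t\to0$ then gives \eqref{eq:kato}. For \eqref{eq:chain}, test \eqref{eq:weak} with $\chi'(\phi)\xi$.
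\end{proof}

The next estimates are instances of the gradient comparisons of Li--Yau \cite{LY}, Kr\"oger \cite{Kr} and Bakry--Qian \cite{BQ}. We give a proof that requires no smoothness of $K$ or $V$.

\begin{proposition}\label{prop:gradient}
Let $\phi$ be an eigenfunction of a convex pair with eigenvalue $\lambda>0$. Then
\begin{enumerate}
\item[(a)] $|\nabla\phi|^2\le\lambda(\|\phi\|_\infty^2-\phi^2)$ a.e. In particular, $\phi$ is $\sqrt\lambda\|\phi\|_\infty$-Lipschitz.
\item[(b)] $|\nabla\phi|\le2e\sqrt\lambda\,\max\phi$ a.e.\ on $\{\phi\ge0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $\lambda=1$. We claim that $g\le\Psi(\phi)$ whenever $\Psi$ is positive, concave and $C^2$ on the range of $\phi$, and satisfies there
\[
E(s):=-\Psi^2\Psi''+s\Psi'-\Psi>0.
\]
Suppose instead that $Q:=\operatorname{ess\,sup}g/\Psi(\phi)>1$. For $1<\kappa<Q$, the function $\xi=(g-\kappa\Psi(\phi))_+$ is nonzero. On $\{\xi>0\}$ we have $g=\xi+\kappa\Psi(\phi)\ge\Psi(\phi)$. So \eqref{eq:kato}, \eqref{eq:chain} and $\Psi''\le0$ give
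\[
\int|\nabla\xi|^2d\nu\le\int\xi\,\big(g-\kappa\phi\Psi'(\phi)+\kappa\Psi''(\phi)g^2\big)\,d\nu\le\int\xi\,\big(\xi-\kappa E(\phi)\big)\,d\nu .
\]
Since $\xi\le(Q-\kappa)\max\Psi$, the right side is negative for $\kappa$ close to $Q$. This contradiction proves the claim.

For (a), take $\Psi(s)=L\sqrt{b^2-s^2}$ with $L>1$ and $b>\|\phi\|_\infty$. Then $E=L^2b^2(L^2-1)/\Psi>0$. Now let $L\downarrow1$ and $b\downarrow\|\phi\|_\infty$.

For (b), take $b>\max\phi$ and define $\Psi$ on $(-\infty,b)$ by $\Psi(b(1-x)e^x)=2bxe^x$ for $x>0$. Then $\Psi'=-2(1+x)/x$, $\Psi''=-2/(bx^3e^x)$ and $E=6be^x/x>0$. The range $s\ge0$ corresponds to $x\le1$, where $\Psi\le2eb$.
\end{proof}

Part (a) bounds the size of superlevel sets, in the spirit of the level set comparisons in \cite{Kr,BQ}. For a domain $\Omega$, the measure $\nu$ is normalized Lebesgue measure.

\begin{lemma}\label{lem:level}
If $\Omega$ is convex and $\|\psi_\Omega\|_\infty=1$, then $\nu(\psi_\Omega>3/5)\le5/13$.
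\end{lemma}

\begin{proof}
Write $\psi=\psi_\Omega$ and rescale so that $\mu_\Omega=1$. Let $\zeta(s)=\arccos(-s)/\sqrt{1-s^2}$ on $(-1,3/5]$, with $\zeta(-1)=1$, and let $\zeta$ be constant on $[3/5,1]$. Since $\zeta(-\cos\vartheta)=\vartheta/\sin\vartheta$, this function is nondecreasing and Lipschitz. It satisfies $(1-s^2)\zeta'=1+s\zeta$ for $s<3/5$. By \eqref{eq:weak} and Proposition~\ref{prop:gradient}(a),
\[
\int\psi\,\zeta(\psi)\,d\nu=\int\zeta'(\psi)|\nabla\psi|^2d\nu\le\int_{\{\psi\le3/5\}}\big(1+\psi\,\zeta(\psi)\big)\,d\nu .
\]
Therefore $\nu(\psi\le\frac35)\ge\frac35\zeta(\frac35)\,\nu(\psi>\frac35)$. Finally, $\frac35\zeta(\frac35)=\frac34(\frac\pi2+\arcsin\frac35)>\frac85$.
\end{proof}

\subsection{Rearrangement on a superlevel set}

We quote the following consequence of Talenti's inequality from \cite[Section 2]{DHT}. Let $D\subset\RR^d$ be a bounded Lipschitz domain with the volume of a ball of radius $R$. Suppose that $u\in C^2(D)\cap C(\overline D)$ solves $-\Delta u=\mu u$, where $0<\sqrt\mu R\le p_d$, and that $u\le m$ on $\partial D$ for some $m>0$. Then
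\begin{equation}\label{eq:talenti}
\max_{\overline D}u\le m/\J_d(\sqrt\mu R).
\end{equation}

\begin{lemma}\label{lem:rearr}
Let $\Omega$ be convex, let $m>0$ satisfy $m\ge\max_{\partial\Omega}\psi_\Omega$, and suppose that $\nu(\psi_\Omega>m)\le\theta\le1$. Then $\max\psi_\Omega\le m/\J_d(\theta^{1/d}p_d)$.
\end{lemma}

\begin{proof}
We may assume $m<\max\psi_\Omega$. Let $m'\in(m,\max\psi_\Omega)$ be a regular value, and let $D$ be a component of $\{\psi_\Omega>m'\}$ containing a maximum point. Then $D$ is a smooth domain, compactly contained in the interior of $\Omega$, with $|D|\le\theta|\Omega|$. The Szeg\H o--Weinberger inequality \cite{We} states that $\mu_\Omega(|\Omega|/|B_1|)^{2/d}\le p_d^2$. So \eqref{eq:talenti} applies to $D$ with $\sqrt{\mu_\Omega}R\le\theta^{1/d}p_d$. By Sard's theorem we may let $m'\downarrow m$.
\end{proof}

\begin{lemma}\label{lem:bessel}
For $d\ge2$ and $0\le x\le1$,
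\[
-\log\J_d(\sqrt{xd})\le\frac x2\Big(1+\frac4{5(d+2)}\Big),\qquad\text{and}\qquad p_d^2\le\frac{(d+2)(d+5)}{d+6}.
\]
\end{lemma}

\begin{proof}
We have $\J_d(\rho)=\prod_i(1-\rho^2/j_i^2)$, where the positive zeros $j_i$ satisfy Rayleigh's formulas \cite[Chapter 15]{Wat}
\[
\sum_i j_i^{-2}=\frac1{2d},\qquad \sum_i j_i^{-4}=\frac1{2d^2(d+2)}.
\]
The second formula gives $xd/j_i^2\le(2(d+2))^{-1/2}\le8^{-1/2}$. On $[0,8^{-1/2}]$ we have $-\log(1-y)\le y+\frac45y^2$. Summing over $i$ proves the first bound.

The number $p_d$ is the first positive critical point of $\rho\J_{d+2}(\rho)$, so it precedes the first zero of $\J_{d+2}$. Let $\tilde j_i$ be the positive zeros of $\J_{d+2}$ and let $y=p_d^2/(d+2)$. Logarithmic differentiation gives
\[
1=2\sum_i\frac{p_d^2/\tilde j_i^2}{1-p_d^2/\tilde j_i^2}\ge y+\frac{y^2}{d+4}.
\]
The last expression is increasing in $y$ and exceeds $1$ at $y=(d+5)/(d+6)$.
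\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $E_d:=1/\J_d((5/13)^{1/d}p_d)=\eta_d(0)/\eta_d((5/13)^{1/d})$ and $x:=(5/13)^{2/d}p_d^2/d$. By the second bound in Lemma~\ref{lem:bessel},
\[
x\Big(1+\frac4{5(d+2)}\Big)\le\Big(\frac5{13}\Big)^{2/d}\Big(1+\frac{1.8}d+\frac{3.2}{d(d+6)}\Big).
\]
The right side is less than $1$, because
\[
\Big(\frac{13}5\Big)^{2/d}\ge e^{1.9/d}\ge1+\frac{1.9}d+\frac{1.8}{d^2}
\quad\text{and}\quad
\Big(0.1+\frac{1.8}d\Big)(d+6)=2.4+0.1d+\frac{10.8}d>3.2 .
\]
The first bound in Lemma~\ref{lem:bessel} now gives $E_d<\sqrt e$.

Normalize so that $\max\psi_\Omega=\|\psi_\Omega\|_\infty=1$, and let $m=\max(3/5,\max_{\partial\Omega}\psi_\Omega)$. Lemmas~\ref{lem:level} and~\ref{lem:rearr} give $1\le mE_d$. Since $E_d<\sqrt e<5/3$, this forces $m>3/5$. Hence $\max_{\partial\Omega}\psi_\Omega=m\ge1/E_d$, and $C_d^*\le E_d$. The optimality of $\sqrt e$ follows from Theorem~\ref{thm:main}.
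\end{proof}

\section{The lower bound construction}\label{sec:lower}

Our domains are \emph{barrels}, a class introduced in \cite{dD}. A barrel is the union of balls of very high dimension $n$, one over each point of a base $K$, with radii that encode a convex potential $V$. The squared norm of an $n$-dimensional Brownian motion grows almost deterministically. The radial variable of the balls therefore acts as a clock, and the eigenvalue equation becomes a heat equation on $K$.

\subsection{Convergence to an effective problem}

Let $(K,V)$ be a convex pair. Adding a constant, we assume $V\ge0$. For $T>0$ and $n>\max V$, set
\begin{equation}\label{eq:barrel}
\begin{gathered}
\Omega_n:=\{(z,w)\in K\times\RR^n:|w|\le\rho_n(z)\},\\
\rho_n(z):=\sqrt{2nT}\Big(1-\frac{V(z)}n\Big),\qquad t_n(w):=T-\frac{|w|^2}{2n}.
\end{gathered}
\end{equation}
Since $\rho_n$ is concave and positive, $\Omega_n$ is a convex body. Its boundary consists of the points with $z\in\partial K$ together with $\Gamma_n:=\{(z,w)\in\Omega_n:|w|=\rho_n(z)\}$. We have $0\le t_n\le T$ on $\Omega_n$, and $t_n=O(1/n)$ on $\Gamma_n$.

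\begin{proposition}\label{prop:barrel}
Suppose that $\lambda=\lambda_{K,V}$ is simple, with eigenfunction $\phi$, and that $\lambda T<1/2$. Let $h(z,t):=e^{\lambda t}P_t\phi(z)$. Then $\mu_{\Omega_n}$ is simple for large $n$, and the first eigenfunctions $\psi_n$ of $\Omega_n$ can be normalized so that
\[
\sup_{(z,w)\in\Omega_n}|\psi_n(z,w)-h(z,t_n(w))|\to0 .
\]
\end{proposition}

Note that $\phi$ is an eigenfunction of the weighted problem, while $P_t$ is the unweighted heat semigroup. A version of this result for smooth pairs with $\lambda T\le1/4$ is proved in \cite{dD}. We need the full range $\lambda T<1/2$, and we give a proof in Section~\ref{sec:barrel}.

\subsection{Optimizing over the effective problems}

Take $\lambda\approx1$, $T\approx1/2$ and $|\phi|\le1$. To obtain the ratio $\sqrt e$, we want $P_T\phi\approx1$ at one interior point, and $|P_t\phi|\le e^{-1/2}$ on $\partial K$ for all but very short times. It is enough to achieve this with a limit of eigenfunctions.

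\begin{definition}
A nonzero continuous function $f$ on an unconditional convex body $K$ is \emph{attainable} if the following holds for every $\epsilon>0$. There is a convex pair $(K,V)$ with $V$ unconditional, such that $\lambda_{K,V}$ is simple, $|\lambda_{K,V}-1|\le\epsilon$, and some corresponding eigenfunction $\phi$ satisfies $\|\phi-f\|_\infty\le\epsilon$.
\end{definition}

\begin{proposition}\label{prop:effective}
For every $0<\epsilon<1/4$ there are an unconditional convex body $K$, an interior point $z_0$ of $K$, and an attainable function $f:K\to[-1,1]$ such that, for all $t\in[\epsilon,1/2]$,
\[
P_tf(z_0)\ge1-\epsilon\qquad\text{and}\qquad\max_{\partial K}|P_tf|\le3/5 .
\]
\end{proposition}

Here is the idea. A very steep potential forces the first eigenfunction to be nearly constant along its gradient flow lines. This is the mechanism behind the ``wings'' of \cite{dD}. However, a flow line on which $f=1$ can be followed backwards until it reaches $\partial K$, so the boundary always contains points where $f=1$. We must arrange that Brownian motion started on the boundary almost never lands at such points.

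The base in \cite{dD} is two-dimensional. We use instead a base of large dimension, with coordinates $(x,y)\in\RR\times\RR^k$, and we exploit the statistics of the coordinates of $y$. A first potential preserves the value $1$ when few coordinates of $y$ are tiny, as is the case for a Gaussian vector. It lowers the value when many coordinates are tiny, or when $|y|$ is large. A second potential acts along two long wings in the $x$ direction and pushes each coordinate of $y$ towards zero. Near the base of a wing it has no effect. From the far end of a wing, it turns any vector perturbed by Gaussian noise into one with many tiny coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:barrel} and~\ref{prop:effective}]
By \eqref{eq:DHT}, only the lower bound on $C_d^*$ is needed. Fix a small $\epsilon$ and take $K,z_0,f$ from Proposition~\ref{prop:effective}. Choose $V$, $\lambda$ and $\phi$ as in the definition of attainability, with the same $\epsilon$. Put $T=1/2-\epsilon$, so that $\lambda T<1/2$. Since $P_t$ is a contraction on $L^\infty$ and $\frac35\sqrt e<1$, there is an absolute constant $C$ such that
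\begin{equation}\label{eq:hbounds}
\begin{aligned}
|h|&\le1+C\epsilon&&\text{on }(K\times\{0\})\cup(\partial K\times[0,T]),\\
h(z_0,t)&\ge e^t-C\epsilon&&\text{for }\epsilon\le t\le T.
\end{aligned}
\end{equation}
For $t\le\epsilon$, the first bound uses only $|f|\le1$. Proposition~\ref{prop:barrel} now gives, as $n\to\infty$,
\[
\max_{\partial\Omega_n}|\psi_n|\le1+C\epsilon+o(1),\qquad \psi_n(z_0,0)\ge e^{1/2-\epsilon}-C\epsilon-o(1).
\]
The bodies $\Omega_n$ are unconditional and have simple first eigenvalue. Their dimensions $n+\dim K$ include all large integers. Letting $\epsilon\to0$ slowly as the dimension grows proves the theorem, apart from smoothness.

To smooth one of these bodies $\Omega$, take smooth unconditional convex bodies $\Omega^j\supset\Omega$ converging to it in the Hausdorff metric. Testing with a Lipschitz extension of $\psi_\Omega$ gives $\limsup\mu_{\Omega^j}\le\mu_\Omega$. First eigenfunctions of $\Omega^j$ with supremum norm $1$ are therefore uniformly Lipschitz, by Proposition~\ref{prop:gradient}. Any subsequential limit has norm $1$ and mean zero on $\Omega$, and solves \eqref{eq:weak} with an eigenvalue at most $\mu_\Omega$. It thus equals $\pm\psi_\Omega/\|\psi_\Omega\|_\infty$, and the ratios converge. Finally, $\mu_{\Omega^j}$ is simple for large $j$. Otherwise we could choose the eigenfunctions to vanish at a fixed point where $\psi_\Omega\ne0$.
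\end{proof}

\section{The effective problem}\label{sec:effective}

This section proves Proposition~\ref{prop:effective}.

\subsection{Transport along a convex gradient flow}

Let $K$ be an unconditional convex body, and let $W\ge0$ be an unconditional convex function on $K$ with Lipschitz gradient. Assume that $K_0:=\{W=0\}$ has nonempty interior, and that the flow $\Phi_t$ of $\dot z=-\nabla W(z)$ maps $K$ into itself for $t\ge0$.

By convexity, each $\Phi_t$ is $1$-Lipschitz, and $\frac{d}{dt}\frac12|\Phi_tz-z'|^2\le-W(\Phi_tz)$ for every $z'\in K_0$. Every trajectory therefore has a limit point in $K_0$, and converges to it. We obtain a $1$-Lipschitz map
\[
\pi_W:=\lim_{t\to\infty}\Phi_t:K\to K_0,
\]
which is the identity on $K_0$. The following lemma is a general form of the wing construction of \cite{dD}.

\begin{lemma}\label{lem:transport}
If $f$ is attainable on $K_0$, then $f\circ\pi_W$ is attainable on $K$.
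\end{lemma}

\begin{proof}
Let $(K_0,V)$ be a convex pair with $V$ unconditional and with simple first eigenvalue $\lambda_0$. Let $\phi_0$ be the eigenfunction, with $\|\phi_0\|_\infty=1$. Extend $V$ to $K$ by $\min_{z'\in K_0}(V(z')+L|z-z'|)$, where $L$ is its Lipschitz constant. The extension is convex, Lipschitz and unconditional.

Let $\lambda_M$ be the first eigenvalue of $(K,V+MW)$, and let $\phi_M$ be any corresponding eigenfunction with $\|\phi_M\|_\infty=1$. It suffices to show that, as $M\to\infty$, we have $\lambda_M\to\lambda_0$ and $\phi_M\to\phi_0\circ\pi_W$ uniformly up to sign. Simplicity for large $M$ then follows, because a multiple eigenvalue has an eigenfunction vanishing at any prescribed point.

The weights $e^{-V-MW}$ converge to $e^{-V}\one_{K_0}$ in $L^1(K)$. Testing with a Lipschitz extension of $\phi_0$, minus its mean, gives $\limsup\lambda_M\le\lambda_0$. By Proposition~\ref{prop:gradient}, the $\phi_M$ are uniformly Lipschitz. Any sequence $M\to\infty$ thus has a subsequence along which $\lambda_M\to\lambda\le\lambda_0$, $\phi_M\to\phi$ uniformly, and $\nabla\phi_M\to\nabla\phi$ weakly-$*$ in $L^\infty$. The limit $\phi$ is Lipschitz, and $\|\phi\|_\infty=1$.

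Let $\zeta$ be smooth with compact support in the interior of $K$. Testing \eqref{eq:weak} with $\zeta e^{V+MW}$ gives
\[
\int_K\nabla\phi_M\cdot(\nabla\zeta+\zeta\nabla V+M\zeta\nabla W)\,dz=\lambda_M\int_K\phi_M\zeta\,dz.
\]
Dividing by $M$ and passing to the limit, we find that $\nabla\phi\cdot\nabla W=0$ almost everywhere.

Since $\nabla W$ is Lipschitz, each $\Phi_t$ is bi-Lipschitz onto its image, so preimages of null sets are null. By Fubini's theorem, for almost every $z$ the Lipschitz function $t\mapsto\phi(\Phi_tz)$ has derivative zero almost everywhere, and is therefore constant. By continuity, $\phi=\phi\circ\pi_W$ on all of $K$. In particular, $\max_{K_0}|\phi|=1$.

Finally, pass to the limit in \eqref{eq:weak} with a fixed Lipschitz test function, and in the condition that $\phi_M$ has mean zero. This shows that $\phi|_{K_0}$ is a mean-zero eigenfunction of $(K_0,V)$ with eigenvalue $\lambda\le\lambda_0$. Hence $\lambda=\lambda_0$ and $\phi|_{K_0}=\pm\phi_0$.
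\end{proof}

\subsection{Choice of parameters}

Fix $0<\epsilon<1/4$, and let $Z$ be a standard normal variable. Choose $r\in(0,1/2]$ such that
\begin{equation}\label{eq:r}
\PP(|v+\sqrt{2t}Z|\le1)\ge4r^2\quad\text{and}\quad\PP(|v+\sqrt{2t}Z|\ge5)\ge4r^2
\qquad\text{for }|v|\le13,\ \epsilon\le t\le\tfrac12 .
\end{equation}
Then choose $\delta\in(0,1)$ such that
\begin{equation}\label{eq:delta}
\PP(|\sqrt{2t}Z|\le9\delta/r)\le r^2/4\qquad\text{for }t\ge\epsilon.
\end{equation}
The dimension $k$ is chosen last. All constants in the rest of this section may depend on $\epsilon$, but not on $k$.

Let $I=[-\pi/2,\pi/2]$ and $B=\{y\in\RR^k:|y|\le9\sqrt k\}$. Write $N_s(y):=\#\{i:|y_i|\le s\}$. We define a \emph{hot} set and a \emph{cold} set by
\begin{align*}
\mathcal H&:=\{y\in B:|y|\le2\sqrt k,\ N_{8\delta/r}(y)\le r^2k/2\},\\
\mathcal C&:=\{y\in B:|y|\ge3\sqrt k\}\cup\{y\in B:|y|\ge r\sqrt k,\ N_\delta(y)\ge r^2k\}.
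\end{align*}

\subsection{The first potential}

\begin{lemma}\label{lem:first}
For large $k$ there is an attainable function $f_1:I\times B\to[-1,1]$ such that $f_1(x,y)=\sin x$ for $y\in\mathcal H$, and $|f_1(x,y)|\le1/2$ for $y\in\mathcal C$.
\end{lemma}

\begin{proof}
Let $\tau$ be a smooth even function with $\one_{[-1,1]}\le\tau\le\one_{[-2,2]}$. Let $A:\RR^2\to[0,1]$ be a smooth function such that
\begin{align*}
A(p,q)&=0\quad\text{if }p\le r^2/4,\text{ or if }p\le4\text{ and }q\le r^2/2,\\
A(p,q)&=1\quad\text{if }p\ge9,\text{ or if }p\ge r^2\text{ and }q\ge r^2.
\end{align*}
Such a function exists because the two conditions define disjoint closed sets. Put
\[
a(y):=A\Big(\frac{|y|^2}k,\ \frac1k\sum_{i=1}^k\tau(y_i/\delta)\Big).
\]
On $B$, both arguments of $A$ are bounded, with gradients of size $O(k^{-1/2})$ and Hessians of operator norm $O(k^{-1})$. Hence there is a constant $C_0\ge1$ such that
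\begin{equation}\label{eq:abounds}
|\nabla a|\le C_0k^{-1/2},\qquad\|\nabla^2a\|\le C_0k^{-1}\qquad\text{on }B.
\end{equation}

Clearly $a=1$ on $\mathcal C$. We claim that $a(sy)=0$ for all $y\in\mathcal H$ and $0\le s\le1$. If $s\le r/4$, then $|sy|^2/k\le r^2/4$. If $s\ge r/4$, then $\tau(sy_i/\delta)\ne0$ forces $|y_i|\le8\delta/r$, so the arguments of $A$ are at most $4$ and $r^2/2$. This proves the claim.

Set $\Lambda=144C_0$ and define, on $I\times B$,
\[
W_1(x,y):=\tfrac12(|y|-1)_+^2+\tfrac\Lambda2\,x^2a(y)^2 .
\]
This function is unconditional and has Lipschitz gradient. Its second term vanishes for $|y|\le r\sqrt k/2$. We take $k$ so large that $r\sqrt k/2\ge2$. The zero set of $W_1$ is then $K_0=I\times\{|y|\le1\}$.

\emph{Convexity.} The second derivative of $\frac12x^2a^2$ in the direction $(\xi,v)\in\RR\times\RR^k$ equals
\[
(a\xi+2x\,\partial_va)^2-3x^2(\partial_va)^2+x^2a\,\partial_v^2a .
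\]
By \eqref{eq:abounds}, this is at least $-C|v|^2/k$. On $\{|y|\ge2\}$, the second derivative of $\frac12(|y|-1)^2$ is at least $|v|^2/2$. So $W_1$ is convex for large $k$.

\emph{The flow.} The gradient flow of $W_1$ is
\[
\dot x=-\Lambda a(y)^2x,\qquad \dot y=-(|y|-1)_+\frac y{|y|}-\Lambda x^2a(y)\nabla a(y).
\]
The last term is $O(k^{-1/2})$ and vanishes for $|y|\le2$. For large $k$, therefore, $|x|$ and $|y|$ are nonincreasing, and $|\dot y|\le9\sqrt k$. In particular the flow preserves $I\times B$.

The first positive Neumann eigenvalue of the unit ball exceeds $1$. Hence the first eigenvalue of the product $K_0$ equals $1$ and is simple, with eigenfunction $\sin x$. By Lemma~\ref{lem:transport}, the function $f_1(x,y):=\sin x_\infty$ is attainable on $I\times B$, where $x_\infty$ is the first coordinate of $\pi_{W_1}(x,y)$.

If $y\in\mathcal H$, then $a$ vanishes on the segment $[0,y]$. The trajectory moves along this segment with $x$ fixed, so $x_\infty=x$. If $y\in\mathcal C$, then by \eqref{eq:abounds} and the speed bound, $a\ge1/2$ along the trajectory up to time $1/(18C_0)$. Thus $|x_\infty|\le\frac\pi2e^{-\Lambda/(72C_0)}=\frac\pi2e^{-2}<\frac12$.
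\end{proof}

\subsection{The second potential}

Let $\beta$ be the even convex function with $\beta(0)=0$ and $\beta'(v)=\max(-1,\min(1,v/\delta))$, and let $b(y)=\sum_i\beta(y_i)$. On $B$ we have $0\le b(y)\le\sum_i|y_i|\le9k$.

Let $F_s$ be the gradient flow of $b$. It moves each coordinate towards zero at speed at most $1$, and at speed exactly $1$ outside $(-\delta,\delta)$. Hence
\begin{equation}\label{eq:F}
|y_i|-s\le|(F_sy)_i|\le\max(\delta,|y_i|-s),\qquad |y|-s\sqrt k\le|F_sy|\le|y|.
\end{equation}
The base of our barrel is the cylinder
\[
K:=\big[-\tfrac\pi2-12\sqrt k,\ \tfrac\pi2+12\sqrt k\big]\times B.
\]
Write $\sigma(x):=(|x|-\pi/2)_+$, and let $\bar x$ be the point of $I$ nearest to $x$.

\begin{lemma}\label{lem:second}
For large $k$ there is an attainable function on $K$ of the form
\begin{equation}\label{eq:f}
f(x,y)=f_1(\bar x,F_{s(x,y)}y),\qquad\text{where}\quad\frac{\sigma(x)^2}{72k}\le s(x,y)\le\frac{\sigma(x)^2}{36k}\le4 .
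\end{equation}
\end{lemma}

\begin{proof}
Let $D(y):=18k-b(y)\in[9k,18k]$ and
\[
W_2(x,y):=\frac{\sigma(x)^2}{2D(y)} .
\]
For $\sigma\ge0$ and $D>0$, the function $\sigma^2/D$ is jointly convex, nondecreasing in $\sigma$ and nonincreasing in $D$. Since $\sigma(x)$ is convex and $D(y)$ is concave, $W_2$ is convex. It is unconditional, has Lipschitz gradient, and vanishes exactly on $I\times B$. Its gradient flow satisfies
\[
\dot\sigma=-\frac\sigma D,\qquad\dot y=-\frac{\sigma^2}{2D^2}\nabla b(y).
\]
The flow preserves $K$, and $y(t)=F_{s(t)}y(0)$ with $\dot s=\sigma^2/(2D^2)$. We have $\frac d{dt}\sigma^2=-4D\dot s$ and $\sigma(t)\to0$. Therefore $36k\,s(\infty)\le\sigma(0)^2\le72k\,s(\infty)$. By Lemma~\ref{lem:transport}, $f:=f_1\circ\pi_{W_2}$ is attainable, and it has the form \eqref{eq:f}.
\end{proof}

\subsection{The heat flow}

\begin{proof}[Proof of Proposition~\ref{prop:effective}]
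Take $K$ and $f$ as in Lemma~\ref{lem:second}. We have $P_tf(x,y)=\EE f(X_t,Y_t)$, where $X$ and $Y$ are independent reflected Brownian motions in the two factors of $K$, started at $x$ and $y$, with generator $\Delta$. Until its first hitting time $T_B$ of $\partial B$, the process $Y$ agrees with a free Brownian motion $\widetilde Y$. The coordinates of $\widetilde Y_t$ are independent, with the laws of $y_i+\sqrt{2t}Z$. The process $X$ is obtained by folding a free Brownian motion, so $\EE|X_t-x|^2\le2t$.

We say that an event is \emph{likely} if its probability tends to $1$ as $k\to\infty$, uniformly in $t\in[\epsilon,1/2]$ and in the starting points under consideration. Write $s=s(X_t,Y_t)$.

\emph{The interior point.} Let $z_0=(\pi/2+k^{1/4},0)$. It is likely that $0\le X_t-\pi/2\le2k^{1/4}$. In that case $\overline{X_t}=\pi/2$, and $s\le\delta$ for large $k$ by \eqref{eq:f}.

The martingale $|\widetilde Y_u|^2-2ku$ has variance $O(k)$ for $u\le1/2$. By Doob's inequality, it is likely that $|\widetilde Y_u|\le2\sqrt k$ for all $u\le1/2$, and then $Y_t=\widetilde Y_t$. By \eqref{eq:delta} and Chebyshev's inequality, it is also likely that $N_{9\delta/r}(\widetilde Y_t)\le r^2k/2$.

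On the intersection of these events, \eqref{eq:F} gives $F_sY_t\in\mathcal H$, so $f(X_t,Y_t)=1$. Since $|f|\le1$, we obtain $P_tf(z_0)\ge1-o(1)$.

\emph{Paths that meet $\partial B$.} The function $G(y)=(81k-|y|^2)^2$ vanishes on $\partial B$ together with its gradient. On $B$,
\[
\Delta G=8|y|^2-4k(81k-|y|^2)\le648k.
\]
So if $Y$ starts on $\partial B$, It\^o's formula gives $\EE G(Y_u)\le324k$ for $u\le1/2$. Also, $G\ge289k^2$ on $\{|y|\le8\sqrt k\}$. By Markov's inequality and the strong Markov property, for every starting point,
\begin{equation}\label{eq:sticky}
\PP\big(T_B\le t,\ |Y_t|<8\sqrt k\big)\le2/k .
\end{equation}
If $|Y_t|\ge8\sqrt k$, then $|F_sY_t|\ge4\sqrt k$ by \eqref{eq:F}, because $s\le4$. Hence $F_sY_t\in\mathcal C$, whatever the value of $X_t$. In particular, $F_sY_t\in\mathcal C$ is likely when $y\in\partial B$.

\emph{The ends of the wings.} The remaining boundary points have $\sigma(x)=12\sqrt k$ and $y\in B$. For these it is likely that $\sigma(X_t)\ge9\sqrt k$, and then $1\le s\le4$ by \eqref{eq:f}.

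Since $|y|^2\le81k$, at least $k/2$ coordinates of $y$ satisfy $|y_i|\le13$. By \eqref{eq:r} and Chebyshev's inequality, it is likely that at least $r^2k$ coordinates of $\widetilde Y_t$ have modulus at most $1$, and that at least $r^2k$ coordinates have modulus at least $5$. By \eqref{eq:F}, the map $F_s$ sends the former into $[-\delta,\delta]$, and leaves the latter with modulus at least $1$. Thus
\[
N_\delta(F_s\widetilde Y_t)\ge r^2k\qquad\text{and}\qquad|F_s\widetilde Y_t|\ge r\sqrt k .
\]
If $T_B>t$, then $Y_t=\widetilde Y_t$, and these inequalities give $F_sY_t\in\mathcal C$. The case $T_B\le t$ is covered by \eqref{eq:sticky}. So $F_sY_t\in\mathcal C$ is again likely.

By Lemma~\ref{lem:first}, we conclude that $|P_tf|\le1/2+o(1)$ on all of $\partial K$. Taking $k$ large completes the proof.
\end{proof}

\section{The barrel problem}\label{sec:barrel}

We now prove Proposition~\ref{prop:barrel}. Constants may depend on $K$, $V$ and $T$, but not on $n$. Let $\mu_n=\mu_{\Omega_n}$, and let $\psi_n$ be any first eigenfunction of $\Omega_n$ with $\|\psi_n\|_\infty=1$.

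\subsection{Estimating the eigenvalue of $\Omega_n$}

The projection of Lebesgue measure from $\Omega_n$ to $K$ has density proportional to $\omega_n:=(1-V/n)^n$, and $\omega_n\to e^{-V}$ uniformly. Testing with $\phi(z)$, minus its mean, gives
\[
\limsup_{n\to\infty}\mu_n\le\lambda<\frac1{2T}.
\]
By Proposition~\ref{prop:gradient}, the functions $\psi_n$ are Lipschitz with a constant independent of $n$.

Let $u$ be the difference between $\psi_n$ and its average over all rotations of $w$. Then $u$ solves the same eigenvalue problem and has mean zero on each sphere $\{z\}\times\{|w|=\rho\}$. Since $\rho^2\le2nT$, the Poincar\'e inequality on spheres gives
\[
\mu_n\int u^2=\int|\nabla u|^2\ge\frac{n-1}{2nT}\int u^2 .
\]
For large $n$ this forces $u=0$, so $\psi_n$ is radial in $w$.

\subsection{Estimating the eigenfunction on $\Gamma_n$}

Define the fiber average
\[
f_n(z):=\fint_{|v|\le1}\psi_n(z,\rho_n(z)v)\,dv .
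\]
The Lipschitz constant of $\rho_n$ is $O(n^{-1/2})$. Therefore the $f_n$ are uniformly Lipschitz, and
\begin{equation}\label{eq:avg}
\nabla f_n(z)=\fint_{|w|\le\rho_n(z)}\nabla_z\psi_n(z,w)\,dw+O(n^{-1/2})\quad\text{a.e.}
\end{equation}
The average of $1-|v|$ over the unit ball is $1/(n+1)$. Since $\psi_n$ is radial in $w$ and uniformly Lipschitz,
\begin{equation}\label{eq:top}
\psi_n(z,w)=f_n(z)+O(n^{-1/2})\qquad\text{on }\Gamma_n .
\end{equation}

From any subsequence, extract a further one along which $\mu_n\to\mu\le\lambda$, $f_n\to f_\infty$ uniformly, and $\nabla f_n\to\nabla f_\infty$ weakly-$*$. Test the equation for $\psi_n$ with a Lipschitz function $\zeta(z)$. By \eqref{eq:avg},
\[
\int_K\nabla f_n\cdot\nabla\zeta\;\omega_n\,dz=\mu_n\int_Kf_n\zeta\,\omega_n\,dz+o(1),\qquad\text{and also}\qquad\int_Kf_n\,\omega_n\,dz=0 .
\]
In the limit, $f_\infty$ has mean zero and solves \eqref{eq:weak} for the pair $(K,V)$, with eigenvalue $\mu$. Hence either $f_\infty=0$, or $\mu=\lambda$ and $f_\infty$ is a multiple of $\phi$.

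\subsection{Estimating the eigenfunction in the interior}

We claim that, along the same subsequence,
\begin{equation}\label{eq:interior}
\sup_{\Omega_n}\big|\psi_n(z,w)-e^{\mu t_n(w)}P_{t_n(w)}f_\infty(z)\big|\to0 .
\end{equation}
Fix $\epsilon>0$. There is a finite linear combination $\tilde f$ of unweighted Neumann eigenfunctions of $K$ with $\|\tilde f-f_\infty\|_\infty\le\epsilon$. Indeed, the functions $P_sf_\infty$ are uniformly Lipschitz by \eqref{eq:commute}, so they converge uniformly to $f_\infty$ as $s\to0$. The eigenfunction expansion of each $P_sf_\infty$ converges uniformly, because $P_s$ is bounded from $L^2$ to $L^\infty$.

Let $H(z,t)=e^{\mu t}P_t\tilde f(z)$. It is Lipschitz in $z$, smooth in $t$, and solves $\partial_tH=\Delta_zH+\mu H$ with Neumann conditions on $\partial K$. Put
\[
v_n(z,w):=H(z,t_n(w)),\qquad q_n(w):=e^{(\mu+1)t_n(w)}\ge1 .
\]
For any smooth function $\chi$,
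\[
\Delta_w\chi(t_n(w))=-\chi'(t_n)+\frac{|w|^2}{n^2}\chi''(t_n),
\]
and $|w|^2/n^2\le2T/n$ on $\Omega_n$. So, uniformly on $\Omega_n$,
\[
(\Delta+\mu_n)v_n=o(1),\qquad(\Delta+\mu_n)q_n=(-1+o(1))\,q_n .
\]
For either choice of sign, let $\xi:=\pm(\psi_n-v_n)-2\epsilon q_n$. For large $n$ we have $(\Delta+\mu_n)\xi\ge0$ in $\Omega_n$. We also have $\xi\le0$ on $\Gamma_n$, by \eqref{eq:top} and because $t_n=O(1/n)$ there.

Extended by zero, $\xi_+$ is a compactly supported Lipschitz function on $K\times\RR^n$. The functions $v_n$ and $q_n$ satisfy the weak Neumann condition on $\partial K\times\RR^n$, and $\psi_n$ satisfies it on $\partial\Omega_n$. Testing with $\xi_+$ therefore gives
\[
\int_{\Omega_n}|\nabla\xi_+|^2\le\mu_n\int_{\Omega_n}\xi_+^2 .
\]
On the other hand, $\xi_+$ vanishes on the boundary of each fiber $\{|w|\le\rho_n(z)\}$. The first Dirichlet eigenvalue of this ball is at least $2n/\rho_n^2\ge1/T$, which exceeds $\mu_n$ for large $n$. Hence $\xi_+=0$, that is, $|\psi_n-v_n|\le2\epsilon q_n$. Since $\epsilon$ was arbitrary, \eqref{eq:interior} follows.

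As $\|\psi_n\|_\infty=1$, \eqref{eq:interior} rules out $f_\infty=0$. Thus $\mu=\lambda$, and $f_\infty=\pm\phi/\max_{K\times[0,T]}|h|$. This identifies every subsequential limit up to sign, and proves the convergence in Proposition~\ref{prop:barrel}.

If $\mu_n$ were multiple for infinitely many $n$, we could choose $\psi_n$ to vanish at a point of $\Gamma_n$ lying over a fixed $z$ with $\phi(z)\ne0$. This would contradict the convergence. \qed

\section{Asymptotics as $d\to\infty$}\label{sec:asymptotics}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
By \eqref{eq:DHT}, for large $d$ we have $\V_d(\alpha)^{2/d}=r_d^2$, where $\eta_d(r_d)=\alpha$, and $r_d^2\to1-2\log\alpha$. It remains to bound $\V_d^{\rm conv}(\alpha)$ from below.

Fix $t_1\in(\log\alpha,1/2)$ and use the barrels from the proof of Theorem~\ref{thm:main}, with $\epsilon$ small and $T=1/2-\epsilon$. By \eqref{eq:hbounds} and continuity, $z_0$ has a neighborhood $U\subset K$ such that $h\ge\alpha(1+C\epsilon)+\epsilon$ on $U\times[t_1,T]$. By Proposition~\ref{prop:barrel}, for large $n$,
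\[
\{\psi_n\ge\alpha\max_{\partial\Omega_n}\psi_n\}\supset U\times\{|w|^2\le2n(T-t_1)\}.
\]
The set on the right occupies a fraction at least $\frac{|U|}{|K|}(1-t_1/T)^{n/2}$ of $\Omega_n$. Hence $\liminf_d\V_d^{\rm conv}(\alpha)^{2/d}\ge1-t_1/T$. Let $\epsilon\to0$, and then $t_1\to\log\alpha$.
\end{proof}

Lemma~\ref{lem:level} is of no use for Theorem~\ref{thm:below} when $-\min\psi_\Omega$ is much larger than $\max\psi_\Omega$. The following lemma replaces it. It shows that in high dimensions only a small fraction of a convex domain can be hotter than its boundary.

\begin{lemma}\label{lem:small}
There are absolute constants $c,C>0$ such that $\nu(\psi_\Omega>\max_{\partial\Omega}\psi_\Omega)\le Cd^{-c}$ for every bounded convex domain $\Omega\subset\RR^d$.
\end{lemma}

\begin{proof}
We may assume that $d$ is large, so that $S_d\le2$. Write $\psi=\psi_\Omega$ and $g=|\nabla\psi|$, and normalize so that $\mu_\Omega=1$ and $\max_{\partial\Omega}\psi=1$. Then $\psi\le2$, and $g\le4e$ on $\{\psi\ge0\}$ by Proposition~\ref{prop:gradient}(b). All constants below are absolute.

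The radial equation for $\eta_d$ gives
\[
|\eta_d'(r)|=p_d^2\,r^{1-d}\int_0^r\eta_d(s)s^{d-1}ds\le\frac{p_d^2S_d}d\le4.
\]
So $\eta_d(r)=1+\delta$ implies $r\le1-\delta/4$. By \eqref{eq:DHT}, for large $d$,
\begin{equation}\label{eq:tail}
\nu(\psi>1+\delta)\le e^{-\delta d/4}\le\delta^3\qquad\text{whenever }d^{-1/2}\le\delta\le1/4 .
\end{equation}

Let $\theta(\delta):=\nu(\psi>1-\delta)$. We claim that there is an absolute constant $\kappa\in[2^{-1/2},1)$ such that, for $\delta$ in the same range,
\begin{equation}\label{eq:decay}
\theta(\delta/2)\le\max\big(\sqrt\delta,\ \kappa\,\theta(\delta)\big).
\end{equation}
To prove this we may assume $\theta(\delta)\ge\sqrt\delta$. Testing \eqref{eq:weak} with $(\psi-1+\delta)_+$ and using \eqref{eq:tail}, we get $\int_{\{\psi>1-\delta\}}g^2\,d\nu\le C\delta\,\theta(\delta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L1}
\int_{\{\psi>1-\delta\}}g\,d\nu\le C\sqrt\delta\,\theta(\delta).
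\end{equation}

Choose a $C^{1,1}$ function $\chi$, supported in $[0,1+2\delta]$ and with $0\le\chi\le3\delta$, such that:
\begin{itemize}
\item $|\chi'|+|\chi''|\le C\delta$ on $[0,1/2]$, and $\chi$ is constant on $[1/2,1-\delta]$;
\item $\chi''=-2/\delta$ on $(1-\delta,1-\delta/2)$;
\item $\chi'=-1$ on $[1-\delta/2,1+\delta]$, and $\chi''=1/\delta$ on $(1+\delta,1+2\delta)$.
\end{itemize}
Combining \eqref{eq:kato} for $\zeta=\chi(\psi)$ with \eqref{eq:chain} for $\xi=g$ yields
\[
-\int\chi''(\psi)g^3\,d\nu\le\int g\,\big(\chi(\psi)-\psi\chi'(\psi)\big)\,d\nu .
\]
Let $\Sigma:=\{1-\delta<\psi\le1-\delta/2\}$. Since $g$ is bounded on $\{\psi\ge0\}$, the last inequality, \eqref{eq:tail} and \eqref{eq:L1} give
\[
\frac2\delta\int_\Sigma g^3\,d\nu\le\frac C\delta\,\nu(\psi>1+\delta)+C\int_{\{\psi>1-\delta\}}g\,d\nu+C\delta\le C\sqrt\delta\,\theta(\delta).
\]
In the other direction, testing \eqref{eq:weak} with $\min((\psi-1+\delta)_+,\delta/2)$ gives $\int_\Sigma g^2\,d\nu\ge\frac\delta4\,\theta(\delta/2)$. H\"older's inequality, $(\int_\Sigma g^2d\nu)^3\le(\int_\Sigma g^3d\nu)^2\,\nu(\Sigma)$, now becomes
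\[
\theta(\delta/2)^3\le C\,\theta(\delta)^2\big(\theta(\delta)-\theta(\delta/2)\big).
\]
So the ratio $\theta(\delta/2)/\theta(\delta)$ is bounded away from $1$, which proves \eqref{eq:decay}.

By induction, \eqref{eq:decay} gives $\theta(2^{-j})\le\kappa^{j-2}$ for all $j\ge2$ with $2^{-j}\ge d^{-1/2}$. Since $\nu(\psi>1)\le\theta(2^{-j})$, the largest such $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Let $d$ be large. Apply Lemma~\ref{lem:rearr} with $m=\max_{\partial\Omega}\psi_\Omega$ and with $\theta=Cd^{-c}$ from Lemma~\ref{lem:small}. Since $p_d^2\le d+2$, we have
\[
x:=\frac{\theta^{2/d}p_d^2}d\le1-c\,\frac{\log d}d.
\]
By Lemma~\ref{lem:bessel},
\[
\log C_d\le\frac x2\Big(1+\frac4{5(d+2)}\Big)\le\frac12-\frac c4\,\frac{\log d}d .
\]
Exponentiating and adjusting the constant proves the theorem.
\end{proof}

\end{document}
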